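\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\NN}{\mathfrak{N}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Anc}{Anc}

\newtheorem*{main}{Main Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}

\begin{document}

\title[Diffeomorphic surfaces with prescribed Chern numbers]
{Diffeomorphism of simply connected algebraic surfaces with prescribed Chern numbers}
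\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for all but finitely many pairs $(\chi,K^2)$ with
$(4+\epsilon)\chi\le K^2\le(9-\epsilon)\chi$, there are at least $e^{c\chi}$
simply connected minimal surfaces of general type with these invariants which
are diffeomorphic but pairwise not deformation equivalent. Here $c>0$ depends
only on $\epsilon$. The surfaces are moreover symplectomorphic for their
canonical symplectic structures.
\end{abstract}

\maketitle

\section{Introduction}

Minimal surfaces of general type in the same connected component of the moduli
space are diffeomorphic. They are even symplectomorphic for Catanese's canonical
symplectic structure, whose cohomology class is $K$ (\cite{C2}). Manetti
\cite{M2} showed that diffeomorphic surfaces need not be deformation equivalent,
but his examples have nontrivial fundamental group.

Catanese and Wajnryb \cite{CW} proved that for every $h$ some simply connected
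$4$-manifold carries $h$ deformation types of minimal surfaces of general type.
Their $(a,b,c)$-surfaces have very special invariants. They satisfy
$K^2<\frac{16}{3}\chi$, they account for only $O(X\log X)$ of the roughly $X^2$
pairs $(\chi,K^2)$ with $\chi\le X$, and the number $h$ is at most linear in $\chi$.

Recently Akhmedov and Katzarkov \cite{AK} showed that the two deformation types
of Horikawa surfaces with $K^2=2\chi-6$ divisible by $16$ are diffeomorphic.
With Auroux \cite{AAK} they proved that these pairs are canonically
symplectomorphic. If one asks only for homeomorphism, Manetti \cite{M1} obtained
$(K^2)^{\frac15\log K^2}$ deformation types along a sequence of invariants.

Simply connected surfaces themselves fill large regions of the
$(\chi,K^2)$-plane (Persson \cite{Pe}, Chen \cite{Ch}), and their slopes
$K^2/\chi$ are dense up to the Bogomolov--Miyaoka--Yau bound $9$ (Roulleau and
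Urz\'ua \cite{RU}). One may therefore ask for which invariants the phenomenon of
\cite{CW} occurs, and with how large an $h$. We prove that it occurs for almost
all invariants of slope greater than $4$, including those of positive signature,
and with $h$ exponentially large.

\begin{main}
For every $\epsilon>0$ there are $c>0$ and $\chi_0$ with the following property.
Let $\chi\ge\chi_0$ and $K^2$ be integers with
$$(4+\epsilon)\chi\le K^2\le(9-\epsilon)\chi .$$
Then there are at least $e^{c\chi}$ simply connected minimal surfaces of general
type with invariants $(\chi,K^2)$ which are pairwise not deformation equivalent,
and which are all canonically symplectomorphic. In particular they are
diffeomorphic by maps preserving the orientation and the canonical class.
\end{main}

Our surfaces $S_J$ depend on some numerical parameters, among them $r$ and $m$,
and on a subset $J\subset\{1,\dots,r\}^2$ with $m$ elements. With the numerical
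parameters fixed, we prove two results about them.

\medskip
\noindent{\bf Theorem \ref{nondef}.} {\em A deformation class contains $S_J$ for
at most $C'(K^2)^3\,(3r)!$ subsets $J$, where $C'$ is an absolute constant.}

\medskip
\noindent{\bf Theorems \ref{diff} and \ref{sympl}.} {\em The surfaces $S_J$ are
orientedly diffeomorphic, and indeed canonically symplectomorphic.}

\medskip
The Main Theorem follows at once. By Proposition \ref{numbers}, every pair
$(\chi,K^2)$ in question is attained with $r^2$ comparable to $\chi$ and
$r^2/4\le m\le 3r^2/4$. There are then at least $2^{r^2/4}$ subsets $J$, whereas
the bound of Theorem \ref{nondef} is $e^{O(r\log r)}$.

The surface $S_J$ is a double cover of a surface $Y$ which is so close to being
a ball quotient that we can determine all its deformations. They all preserve a
grid of singular points of type $A_2$. The branch curve passes through the part
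of the grid selected by $J$, and a topological argument shows that it can never
leave these points. In the differentiable category, on the contrary, one can
smooth the unused points of the grid and then move the others freely.

Several ideas come from earlier work. The surface $Y$ is built on Hirzebruch's
arrangement of elliptic curves \cite{Hi}, by the covering method of \cite{BHH}.
Adding curves to this arrangement in order to kill the fundamental group is the
idea of \cite{RU}. Comparing surfaces through local smoothings of selected
singular points goes back to \cite{M2} and, for symplectic structures, to
\cite{C2}. As in \cite{CW} and \cite{M1}, we separate deformation types by
showing that a double cover structure is open and closed in the moduli space.

The paper is organized as follows. In section 2 we construct the surfaces and
compute their invariants. In section 3 we show that the map to $Y$ survives in
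small deformations. Section 4 contains the topological invariant which recovers
$J$, and section 5 the proof of Theorem \ref{nondef}. Section 6 proves
diffeomorphism. Section 7 proves symplectomorphism and says what remains open.

\section{The surfaces $S_J$}

A \emph{canonical surface} is a projective surface with at most rational double
points and with ample canonical class. Divisor classes keep their names when they
are pulled back.

Let $\zeta=e^{2\pi i/3}$, $\EE=\C/\Z[\zeta]$ and $A=\EE\times\EE$. Consider the
maps $A\to\EE$ given by
$$\ell_0=u-v,\quad \ell_1=u,\quad \ell_2=v,\quad \ell_3=u+v,\quad \ell_4=u-\zeta v .$$
Any two of $\ell_1,\dots,\ell_4$ give an isomorphism $A\to\EE^2$, and so do
$\ell_1,\ell_0$. The Kummer surface $Q=A/\pm1$ is simply connected and has $16$
nodes. Each $\ell_i$ induces a fibration $q_i:Q\to\PP^1$ with four double fibres,
which contain the nodes; the other fibres are smooth. Let $F_i$ be the class of
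a fibre and put $H=F_1+\dots+F_4$. Then
$$F_iF_j=2\quad(1\le i<j\le4),\qquad F_0F_1=F_0F_2=2,\quad F_0F_3=8,\quad F_0F_4=6 .$$
Since $F_0+F_3\sim2F_1+2F_2$, the class $2H-F_0$ is nef. We fix a very ample
multiple $H_0$ of $H$.

The kernels of $\ell_1,\dots,\ell_4$ cover only $13$ of the $16$ points of $A[2]$,
and $\ell_0=\ell_3$ on $A[2]$. So we can fix $a_0\in A[2]$ with $\ell_i(a_0)\ne0$
for all $i$. Let $n$ be a positive multiple of $6$ and $N=n^2/2$. For
$1\le i\le4$ the image $T_i\subset Q$ of $\{n\ell_i=\ell_i(a_0)\}$ consists of $N$
smooth fibres of $q_i$. It is given by a polynomial $f_i(q_i)$ of degree $N$. Any
two of the $T_i$ meet transversally, and always in the same $2N^2$ points, the
\emph{quadruple points}. These do not lie on the double fibres of $q_0$. Let
$P\to Q$ be their blow-up, $E=K_P$ the exceptional divisor, and $T_i'$ the strict
transforms.

Call a fibre of $q_0$ \emph{ordinary} if it is smooth and contains no quadruple
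point. Let $r\ge1$, $k=3r$ and $\kappa=k+3$. Let $U$ be the variety of ordered
$\kappa$-tuples of distinct ordinary fibres. For a point of $U$ let
$\Phi_1=\{g_1(q_0)=0\}$ be the sum of the first $k$ fibres, and let
$\Phi_2=\{g_2(q_0)=0\}$ be the sum of the last three. We define $p:Y\to P$ as the
normalization of $P$ in the field obtained by adjoining $z_1,z_2$, where
\begin{equation}\label{eqY}
z_1^3=f_1f_2g_1,\qquad z_2^3=f_3f_4g_2 .
\end{equation}
This gives a family $\sY\to U$. The Galois group is
$G=\langle\gamma_1,\gamma_2\rangle\cong(\Z/3)^2$, where $\gamma_i$ multiplies
$z_i$ by $\zeta$. The branch curves are $E$ and
$$D_1=T_1'+T_2'+\Phi_1,\qquad D_2=T_3'+T_4'+\Phi_2 .$$
By the theory of abelian covers \cite{Pa}, $p_*\hol_Y=\bigoplus L_\theta^{-1}$.
Here $\theta=(\theta_1,\theta_2)$ runs through $\{0,\frac13,\frac23\}^2$, and
$$L_\theta=\theta_1(NF_1+NF_2+kF_0)+\theta_2(NF_3+NF_4+3F_0)
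-\lfloor2\theta_1+2\theta_2\rfloor E .$$
We also need the normalization $W$ of $P$ in
$\C(A)(\sqrt[3]{f_1f_2},\sqrt[3]{f_3f_4})$. Put $K_0=\frac23NH-E$.

\begin{lem}\label{YW}
(i) The singularities of $Y$ are points $A_1$ over the nodes of $Q$, and three
points $A_2$ over each node of $D_1$ and each node of $D_2$. The family $\sY$ is
locally analytically trivial.

(ii) $K_Y=K_0+\frac23\kappa F_0$ is ample, and
$$K_Y^2=78N^2+144N\kappa,\qquad \chi(\hol_Y)=\tfrac13(26N^2+62Nk)+82N+18 .$$

(iii) $W$ is a smooth compact ball quotient, and $K_W-sH$ is ample for $s<N/6$.
\end{lem}

\begin{proof}
Locally analytically, $Y$ is obtained by extracting cube roots of the local
equations of $E$, $D_1$ and $D_2$. For instance, where $E=\{\xi=0\}$ meets
$T_1'=\{\eta=0\}$, the two radicands are $\xi^2\eta$ and $\xi^2$ up to units.
This gives (i) and the formula for $K_Y$. In the same way $W$ is smooth, with
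$K_W=K_0$.

The system $|NF_1+NF_2-E|$ has no base points, as it contains $T_1'+|NF_2|$ and
$T_2'+|NF_1|$. The same holds with the indices $3,4$. Hence $NH-2E$ is nef, and it
is positive on the components of $E$. So
$K_0-sH=\frac12(NH-2E)+(\frac N6-s)H$ is ample for $s<N/6$.

The numbers in (ii) follow from $K_0^2=26N^2/3$ and
$\chi(\hol_Y)=\sum_\theta\big(2+\frac12L_\theta(L_\theta+E)\big)$. The same
computation on the blow-up of $A$ gives $K_W^2=156N^2$ and
$\chi(\hol_W)=52N^2/3$. Thus $K_W$ is ample and $K_W^2=9\chi(\hol_W)$, so $W$ is a
ball quotient by Yau's theorem \cite{Y}.
\end{proof}

We now choose integers $\mu,\nu,m_1,m_2\ge0$ and $0\le m\le r^2$, and we always
assume
\begin{equation}\label{large}
\min(N,\mu)\ge C\,(r+\nu+m_1+m_2)
\end{equation}
for a large absolute constant $C$. Put
$$M=\mu H+\nu(F_1-F_2),\qquad l=3r+1,$$
and let $L$ be the pull-back of $M$ to $Y$. By \eqref{large}, $M$ stays very ample
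after subtracting $O(r+m_1+m_2)$ classes $F_i$ or $H_0$. We use this without
further comment.

We write $(x,y)=(q_1,q_0):Q\to\PP^1\times\PP^1$, a map of degree two, and take
$f_1(x)$ monic of degree $N$. Fix $r$ of its roots $x_1,\dots,x_r$, and let
$y_1,\dots,y_k$ be the roots of $g_1$. For $J\subset\{1,\dots,r\}^2$ with $|J|=m$,
let $\tilde J\subset Y$ be the preimage of the points $(x_i,y_j)$, $(i,j)\in J$.
It consists of $6m$ points $A_2$.

The branch curve will be $B=B'+F_*+B''\in|2M|$. The first two summands do not
depend on $J$. Fix $\Phi_2$, and choose $m_1+m_2$ points where $T_1$ meets the
first fibre of $\Phi_2$. Let $\xi,\eta$ be local equations of $T_1,\Phi_2$ at
these points. Let $B'\in|2M-(l+1)F_0-lF_1|$ be general among the curves whose
$2$-jet is proportional to $\eta+\xi^2$ at the first $m_1$ points, and to
$\eta^2+\xi^2$ at the others. Let $F_*$ be a general fibre of $q_0$, and let
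$\varphi(x)$ be a general polynomial of degree $l$.

Choose the coordinate $y$ so that all fibres with $|y|\le3$ are ordinary and not
contained in $\Phi_2+F_*$, and so that $\sum T_i+B'+\{\varphi=0\}$ is smooth over
this disc. The last summand $B''$ is the zero divisor on $Q$ of a polynomial
\begin{equation}\label{eqe}
e(x,y)=\varphi(x)y^l+\sum_{j<l}e_j(x)y^j,\qquad\deg e_j\le l,
\end{equation}
with $e=\partial e/\partial x=0$ at $(x_i,y_j)$ for all $(i,j)\in J$. We take the
$y_j$ and the $e_j$ small, and otherwise general.

Such polynomials exist, because polynomials of bidegree $(3r-1,3r-1)$ interpolate
arbitrary $2$-jets on an $r\times r$ grid. Rescaling $y$ makes the $y_j$ and $e_j$
small. We may add to $e$ multiples of $\prod_{i\le r}(x-x_i)^3$ and of
$\prod_{j\le r}(y-y_j)^3$, so there are no further base points with $y\ne\infty$.
For $|y|\ge1$ the curve $B''$ is close to $\{\varphi=0\}$. Hence, by Bertini's
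theorem, $B$ avoids the nodes of $Q$ and the quadruple points, and $B+D_1+D_2$ has
normal crossings away from the prescribed points.

The double cover $X_J'$ of $Y$ branched along the pull-back of $B$ has therefore
the following singularities, besides rational double points. We give the leading
terms of their equations, and the amounts by which the minimal resolution lowers
$\chi$ and $K^2$.
$$\begin{array}{c|c|c|c}
\text{number}&\text{equation}&\text{exceptional curve}&\text{loss in }(\chi,K^2)\\ \hline
6m&z^3=\xi(w^2-\xi^2)&\text{genus }1,\ \text{square }-3&(1,3)\\
m_1&w^2=z_2^3+z_1^6&\text{genus }1,\ \text{square }-1&(1,1)\\
m_2&w^2=z_2^6+z_1^6&\text{genus }2,\ \text{square }-2&(3,8)
\end{array}$$
The points in the first row lie over $\tilde J$. Their equation comes from
$z^3=\xi\eta$ and $w^2=\eta+\xi^2$.

\begin{df}
$S_J$ is the minimal resolution of $X_J'$, and $X_J$ is obtained by resolving only
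the singular points in the table.
\end{df}

Lemma \ref{adjoint} will show that $S_J$ is minimal of general type, with canonical
model $X_J$.

\begin{prop}\label{inv}
$S_J$ is simply connected, and its invariants are
$$\chi=\chi'-6m-m_1-3m_2,\qquad K^2=K'^2-18m-m_1-8m_2,$$
where
\begin{align*}
\chi'&=2\chi(\hol_Y)+72N\mu+54\kappa\mu+108\mu^2-18\nu^2,\\
K'^2&=2K_Y^2+576N\mu+432\kappa\mu+432\mu^2-72\nu^2 .
\end{align*}
\end{prop}

\begin{proof}
We have $K_YL=144N\mu+108\kappa\mu$ and $L^2=216\mu^2-36\nu^2$. The invariants
follow from the double cover formulae and the table.

The fibration $S_J\to\PP^1$ induced by $q_0$ has connected fibres, since $D_1$,
$D_2$ and $B$ all meet the general fibre of $q_0$. Every fibre has a reduced
component. Over $\Phi_1+\Phi_2$ it is an exceptional curve of a point $A_2$. Over
$F_*$ and over the double fibres it is the exceptional curve of a point $A_1$.
Hence the fundamental group of a general fibre, and so of every fibre, surjects
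onto $\pi_1(S_J)=\pi_1(X_J)$ (\cite[Lemma 1.5]{No}).

The group $G'=G\times\langle\gamma_3\rangle$ acts on $X_J$, where $\gamma_3$ is the
covering involution. Let $C_1,C_2,C_3\subset X_J$ be the strict transforms of the
preimages of $D_1,D_2,B$. The curve $C_i$ is fixed pointwise by $\gamma_i$ and
contains a whole fibre. It is connected, because its horizontal components meet
this fibre and each vertical component meets a horizontal one. Therefore the
preimage of $C_i$ in the universal cover $X^u$ of $X_J$ is connected, and exactly
one lift $\tilde\gamma_i$ of $\gamma_i$ fixes it pointwise.

By uniqueness, $\tilde\gamma_i$ commutes with all lifts of elements of $G'$, and it
has the same order as $\gamma_i$. So the $\tilde\gamma_i$ generate a group
$\tilde G\cong G'$. Remove from $Q$ the quadruple points and the images of the
points in the table. Over the remaining open set, all stabilizers in $G'$ are
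generated by some of the $\gamma_i$. Hence $X^u/\tilde G$ restricts to a connected
unramified cover of this set, with group $\pi_1(X_J)$. But $Q$ minus finitely many
smooth points is simply connected.
\end{proof}

In particular $H^1(\hol_Y)=0$ for all members of $\sY$.

\begin{prop}\label{numbers}
Let $\epsilon>0$. Every pair of integers with
$(4+\epsilon)\chi\le K^2\le(9-\epsilon)\chi$ and $\chi$ large occurs in Proposition
\ref{inv}, for parameters which satisfy \eqref{large} and $r^2/4\le m\le3r^2/4$.
Moreover $r^2/\chi$ lies between two positive constants depending only on
$\epsilon$.
\end{prop}

\begin{proof}
Let $r=\lfloor\delta N\rfloor$. For $\mu=\lambda N$ and $\nu=0$ we have
$$(\chi'-3r^2,\ K'^2-9r^2)=N^2\big(a_\delta(\lambda),b_\delta(\lambda)\big)+O(N),$$
where $a_\delta,b_\delta$ are polynomials in $\delta$ and $\lambda$ with
$$a_0=\tfrac{52}3+72\lambda+108\lambda^2,\qquad b_0=156+576\lambda+432\lambda^2 .$$
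The ratio $b_0/a_0$ equals $9$ at $\lambda=0$ and tends to $4$ at infinity. Choose
$0<\lambda_1<\lambda_2$, and then $0<\delta<\min(1,\lambda_1)/2C$, so that on
$[\lambda_1,\lambda_2]$ the function $a_\delta$ is positive and $b_\delta/a_\delta$
takes all values in $[4+\epsilon,9-\epsilon]$. From now on the constants depend
only on $\epsilon$.

Given $(\chi,K^2)$, pick $\lambda$ with $b_\delta/a_\delta=K^2/\chi$. The possible
values of $N$ have gaps $O(\sqrt N)$. So we can choose $N$ with
$$(\chi,K^2)=N^2\big(a_\delta(\lambda),b_\delta(\lambda)\big)+O(N^{3/2}).$$
Write $K'^2-3\chi'=\Psi(\mu)-18\nu^2$. For $\mu=O(N)$ the differences
$\Psi(\mu+1)-\Psi(\mu)$ are positive and of order $N$. Let $\mu$ be the least
positive integer with $\Psi(\mu)\ge K^2-3\chi$. Then $\mu=\lambda N+O(\sqrt N)$.
Let $\nu\ge0$ be the least integer with
$$u:=K^2-3\chi-\Psi(\mu)+18\nu^2\ge10 .$$
Then $\nu$ and $u$ are $O(\sqrt N)$, and $v:=\chi'-\chi=3r^2+O(N^{3/2})$.

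It remains to solve $2m_1+m_2=u$ and $6m+m_1+3m_2=v$. Take $0\le m_1\le5$ with
$m_1\equiv v-3u\pmod 6$, and put $m_2=u-2m_1$ and $m=(v-3u+5m_1)/6$. Then
$m=r^2/2+O(N^{3/2})$, and all the requirements hold for large $N$.
\end{proof}

\section{Double covers of $Y$ and their deformations}

Let $Y$ be any member of $\sY$. Let $b\in H^0(Y,2L)$ be such that
$X'=\{w^2=b\}$ is reduced and irreducible, and let $S$ be the minimal resolution of
the normalization of $X'$. The direct image of $\omega_S$ on $Y$ is
$$\omega_Y\oplus(\omega_Y\otimes L\otimes\sJ)$$
for an ideal sheaf $\sJ$. We put $H^-=H^0(\omega_Y\otimes L\otimes\sJ)$. This is the
space of sections $s$ of $\omega_Y\otimes L$ for which $s/w$ is holomorphic on $S$.

\begin{df}
The section $b$ is \emph{admissible} if $p_g(S)=p_g(S_J)$ and every $s\in H^-$
vanishes on $\tilde J$.
\end{df}

The section defining $S_J$ is admissible, since $X'_J$ has nonrational singularities
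over $\tilde J$. Put $\Delta=m_1+3m_2$ and $f_0=\prod_{i\le r}(x-x_i)$. Let $\Sigma$
be the sum of $\Phi_1$, $\Phi_2$ and the four double fibres of $q_0$.

\begin{lem}\label{adjoint}
Let $b$ be admissible.

(i) Every curve in the support of $\hol_Y/\sJ$ lies over $E+T_1'$.

(ii) There is $h\in H^0(Q,(\Delta+1)H_0)$, vanishing on no component of $\Sigma$,
such that $hf_0\in\sJ$ outside $p^{-1}(E)$.

(iii) $S$ is minimal of general type, and $S\to Y$ factors through a morphism
$\pi:X\to Y$ from the canonical model.
\end{lem}

\begin{proof}
By Kawamata--Viehweg vanishing, the direct image of $\omega_Y(3H_0)$ on $Q$ is
$0$-regular, hence globally generated. So $\omega_Y(3H_0)$ is generated outside
$p^{-1}(E)$, and its sections take arbitrary values on each finite fibre of $Y\to Q$.
Multiplying by sections of $H_0$ and by Lagrange polynomials in $x,y$, we see that
$\tilde J$ imposes $6m$ independent conditions on $|K_Y+L|$. By Proposition
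\ref{inv}, $H^-$ has codimension $6m+\Delta$ in $H^0(K_Y+L)$. It has therefore
codimension $\Delta$ in the space of sections vanishing on $\tilde J$.

Take a general section $s$ of $K_Y+L-rF_1-(\Delta+1)H_0$. The space
$$\Lambda_s=\{h\in H^0(Q,(\Delta+1)H_0): hf_0s\in H^-\}$$
has codimension at most $\Delta$. Its restriction to any irreducible curve of $Q$
thus has dimension at least $2$. As $s$ avoids the associated points of $\hol_Y/\sJ$
outside $p^{-1}(E)$, we get (i) and (ii).

Let $C\subset S$ be a rational curve not contracted in $Y$. It does not lie over
$E+T_1'$, because the curves of $Y$ over $E$ have genus $2$ and the components of
$T_1'$ are elliptic. Choosing $s$ nonzero on the image of $C$, we find
$h^0(K_S|_C)\ge2$. So $K_SC>0$. Hence $S$ has no $(-1)$-curves, and all its
$(-2)$-curves are contracted in $Y$. It is of general type since it dominates $Y$.
\end{proof}

\begin{prop}\label{stable}
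Let $b$ be admissible, and let $\sX\to\DD$ be a deformation of $X$ over a disc.
After shrinking $\DD$, there are a map $\DD\to U$ and a morphism
$\sX\to\sY\times_U\DD$ over $\DD$ which extends $\pi$.
\end{prop}

\begin{proof}
Since $Y$ is a local complete intersection, $\Omega_Y$ has a locally free resolution
of length one, and this stays exact when pulled back to $X$. The obstruction to
extending $\pi$ from one order to the next lies in $\Ext^1(\pi^*\Omega_Y,\hol_X)$.
If we change the map to $U$ at that order, the obstruction changes by an element in
the image of
\begin{equation}\label{KS}
T_U\longrightarrow\Ext^1(\Omega_Y,\hol_Y)\longrightarrow\Ext^1(\pi^*\Omega_Y,\hol_X).
\end{equation}
So if \eqref{KS} is onto, the Douady space of morphisms from fibres of $\sX$ to
fibres of $\sY$ is smooth over $\DD$ at $\pi$, and has a local section
(cf.\ \cite{Ho2}).

The second arrow in \eqref{KS} is injective, since $\hol_Y$ is a direct summand of
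$R\pi_*\hol_X$. So is the first. Indeed $Y$ has no vector fields, so a trivialization
of a first order deformation in $\sY$ is unique, hence $G$-equivariant. It descends
to $P$, which has no vector fields either. Thus the fibres in $\Phi_1+\Phi_2$ do not
move.

By Serre duality and $R^1\pi_*\omega_X=0$, it now suffices to prove
$$h^1(Y,\sF)\le\kappa,\qquad\sF:=(\Omega_Y\otimes\pi_*\omega_X)/\text{torsion}.$$
Note that the torsion has finite support. Let $\rho:Y\to\PP^1$ be induced by $q_0$.

\medskip\noindent{\bf Step I: reduction to the fibres in $\Sigma$.}
Normalize the ball metric on $W$ so that the curvature of $K_W$ is three times the
K\"ahler form. The Nakano curvature form of $\Omega_W$ is then
$\sum|t_{ij}|^2+|\sum t_{ii}|^2$ (cf.\ \cite{CV}). Hence $\Omega_W\otimes\sL$ is Nakano
positive whenever $K_W+3\sL$ is ample. By Lemma \ref{YW} and \eqref{large}, this holds
for $\sL=sF_0$ with $s\ge-\kappa-4$.

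Let $W'$ be a smooth projective model of the compositum of $\C(X)$ and $\C(W)$, with
morphisms $\psi:W'\to W$ and $\psi':W'\to Y$. We take it so that the Galois group
$\Gamma$ over $\C(X)$ acts on it. For $s\ge-\kappa-4$ the bundle
$\psi^*\Omega_W(sF_0)$ is Nakano semipositive, and positive on a dense open set. By the
Bochner--Kodaira--Nakano identity, every harmonic $(2,1)$-form with values in it is
zero (\cite{GR}). Therefore the sheaf
$$\sG=\big(\psi'_*(\psi^*\Omega_W\otimes\omega_{W'})\big)^\Gamma$$
satisfies $H^1(Y,\sG(sF_0))=0$ for $s\ge-\kappa-4$.

Both $\sF$ and $\sG$ consist of meromorphic sections of $\Omega_S\otimes\omega_S$. They
agree outside $\Sigma$, where $Y$ and $W$ are locally isomorphic over $P$. We claim that
$\sG':=\sG(-\Sigma)$ is contained in $\sF$. Recall that a meromorphic $2$-form is
holomorphic exactly when it is locally $L^2$. The claim is clear where $W\to P$ is
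\'etale, and two cases remain.

At a point where a fibre $\{\eta=0\}$ in $\Phi_1+\Phi_2$ meets $T_i=\{\xi=0\}$, a
section of $\sG$ has the form $\frac{d\xi}{\xi}\otimes\alpha+d\eta\otimes\beta$, where
$|\xi|^{-1/3}\alpha$ and $\beta$ are $L^2$. If $Y$ is smooth there, then $\xi^{1/3}$ is a
coordinate on $Y$ and the section lies in $\sF$. Otherwise $Y$ is given by
$z^3=\xi\eta$, and
$$\eta\,\frac{d\xi}{\xi}\otimes\alpha=3\,dz\otimes\frac{\eta\alpha}{z}-d\eta\otimes\alpha,
\qquad\Big|\frac\eta z\Big|=|\xi|^{-1/3}|\eta|^{2/3}.$$
So $\eta$ times the section lies in $\sF$.

Along a double fibre, $Y$ and $W$ are locally isomorphic over $P$ except at the nodes.
At a node take coordinates $s_1,s_2$ on $A$ such that the fibre is $\{s_1^2=0\}$. A
section of $\sG$ is $ds_1\otimes\alpha_1+ds_2\otimes\alpha_2$, where the forms
$s_i\alpha_j$ are holomorphic on $S$. The claim follows from
$$s_1^2\,ds_1=\tfrac12s_1\,d(s_1^2),\qquad
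s_1^2\,ds_2=s_1\,d(s_1s_2)-\tfrac12s_2\,d(s_1^2).$$

Now $H^1(\sG'(sF_0))=0$ for all $s\ge0$. The Leray spectral sequence gives
$H^1(\rho_*\sG')=0$ and $R^1\rho_*\sG'=0$. Since $\rho_*\sF/\rho_*\sG'$ has finite
support, also $H^1(\rho_*\sF)=0$. Hence $h^1(\sF)$ is the length of $R^1\rho_*\sF$, and
this sheaf is supported under $\Sigma$.

\medskip\noindent{\bf Step II: the contribution of a fibre $F$ in $\Sigma$.}
We work near $F$. Let $\sL$ be either $\hol_Q$ or the ample class
$M-rF_1-(\Delta+1)H_0$. In the second case, multiplication by the section $hf_0$ of
Lemma \ref{adjoint} maps $\omega_Y\otimes\sL$ to $\omega_Y\otimes L\otimes\sJ$, and the
support of the cokernel is finite over $\PP^1$. So $R^1\rho_*\sF$ is a quotient of the
sum of the two sheaves $R^1\rho_*(\Omega_Y\otimes\omega_Y\otimes\sL)$.

Let $R_j$ be the reduced preimage of $T_j'$. If $Y$ is smooth along $R_j$ near $F$, the
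differential of $q_j$ gives a map
$$\sN_j:=q_j^*\omega_{\PP^1}(2R_j)\longrightarrow\Omega_Y .$$
The line bundle $\sN_j$ is numerically $(\frac23N-2)F_j$, so it is $\rho$-ample. By
relative Kawamata--Viehweg vanishing,
$R^1\rho_*(\sN_j\otimes\omega_Y\otimes\sL)=0$.

If $F$ is a double fibre, then $\sN_1$ and $\sN_2$ generate $\Omega_Y$ at the generic
points over $F$. So $F$ contributes nothing.

Let $F\subset\Phi_1$; the case of $\Phi_2$ is symmetric. Let $R=\{z_1=0\}$, so that
$3R=p^*D_1$. The relative differentials of $Y\to Y/\gamma_1$ form the quotient
$\hol_{2R}(-R)$ of $\Omega_Y$. The kernel contains $\sN_3+\sN_4$, with equality at the
generic points over $F$. Hence
$$R^1\rho_*(\Omega_Y\otimes\omega_Y\otimes\sL)=
R^1\rho_*\big(\omega_Y(-R)|_{2R}\otimes\sL\big).$$
As an $\hol_P$-module, $\omega_Y(-R)|_{2R}$ is a sum of $\gamma_1$-eigensheaves of
$$p_*(\omega_Y|_{3R})=\bigoplus_\theta(\omega_P\otimes L_\theta)|_{D_1}.$$
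Near $F$ the bundle $\omega_P$ is trivial and $D_1-F$ is horizontal. So the length we
seek is at most $\sum_\theta h^1(F,L_\theta\otimes\sL)$. On the elliptic curve $F$ all
these bundles have positive degree, unless $\theta=0$ and $\sL=\hol_Q$. Thus each of the
$\kappa$ fibres in $\Phi_1+\Phi_2$ contributes at most $1$.
\end{proof}

\section{Anchored fixed points}

Let $X$ be a canonical surface and $\pi:X\to Y$ a morphism of degree two onto a member
of $\sY$. The covering involution $\iota$ is biregular on $X$. We shall attach to $\pi$ a
set of singular points of $Y$.

Near a singular point fixed by $\iota$, the surface $X$ is a hypersurface $\{f=0\}$ in
$\C^3$, with $\iota$ linear and $\iota^*f=\pm f$. The equivariant deformations of this
germ are induced from a vector space of perturbations of $f$ with the same sign. The
general one is smooth. If the sign is $+$, add a constant. If it is $-$, the fixed
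subspace has dimension at most one, because $X$ is normal, and it suffices to add a
general anti-invariant linear form. The smooth fibres are thus parametrized by a
connected set, and the equivariant Milnor fibre is well defined.

Replace small neighbourhoods of all singular points of $X$ by their Milnor fibres,
equivariantly. We get a closed $4$-manifold $X^\flat$ with an involution, and a map
$X^\flat\to X$ which is a homeomorphism over the smooth locus. Each isolated fixed point
of $X^\flat$ gives a node of $X^\flat/\iota$. Let $V$ be the $4$-manifold obtained by
resolving these nodes with spheres of square $-2$. The induced map $V\to Y$ is a
homeomorphism over the complement of a finite set. Put
$$\Lambda=\ker\big(H_2(V,\Z)\to H_2(Y,\Z)\big)/\text{torsion}.$$

\begin{df}
An isolated fixed point of $X^\flat$ is \emph{anchored} if the class of its sphere lies in
no unimodular sublattice of $\Lambda$. We write $\Anc(\pi)\subset Y$ for the set of images
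of the anchored points.
\end{df}

\begin{lem}\label{anchor}
(i) $\Anc(\pi)$ consists of singular points of $Y$.

(ii) In a family of morphisms $\pi_t:X_t\to Y_t$, the set $\Anc(\pi_t)$ is a locally
constant subset of $\operatorname{Sing}Y_t$.

(iii) If $X$ is birational over $Y$ to $\{w^2=b\}$, with $b\in H^0(2L)$, then every
$s\in H^-$ vanishes on $\Anc(\pi)$.

(iv) For $\pi:X_J\to Y$ we have $\Anc(\pi)=\tilde J$.
\end{lem}

\begin{proof}
(i) The preimage in $V$ of a small ball around a smooth point of $Y$ has boundary $S^3$.
Its intersection lattice is therefore a unimodular sublattice of $\Lambda$. It contains
the spheres of all isolated fixed points over that point.

(ii) Fix small Milnor balls around the singular points of $X_0$. For small $t$, the part
of $X_t$ in such a ball is a fibre of the equivariant deformation above, and smoothing
its singular points gives the general fibre. So $X_t^\flat$ and $X_0^\flat$ are
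equivariantly diffeomorphic. After a topological trivialization of the family $Y_t$, their
maps to $Y_0$ are uniformly close, hence homotopic. Thus $\Lambda$ and the anchored points
are preserved. The images of the anchored points move only slightly, so by (i) they do
not move.

(iii) Suppose that $s\in H^-$ does not vanish at $o\in Y$. Then $s/w$ generates
$\omega_{X'}$ over $o$ and is holomorphic on $S$. So $X'$ is normal with at most rational
double points there, and it coincides with $X$ because $K_X$ is ample. On the Zariski
tangent space of $\{w^2=b\}$ at a fixed point, $\iota$ has just one eigenvalue $-1$. The
same is then true at the fixed points of the Milnor fibre. So $X^\flat$ has no isolated
fixed point over $o$.

(iv) The singular points of $X_J$ lie either over nodes of $B$, where $X_J/\iota$ is smooth,
or in free orbits. The Milnor fibre of a rational double point is diffeomorphic to its
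minimal resolution (\cite{Tj}). Hence $V$ is diffeomorphic to a resolution of $Y$, and
$\Lambda$ is the negative definite lattice of exceptional curves. It is the orthogonal sum
of the parts lying over the various points of $Y$.

There are no fixed points over $\operatorname{Sing}Y\setminus\tilde J$. Over a point of
$\tilde J$, the surface $X_J$ is the blow-up of $z^3=\xi(w^2-\xi^2)+\cdots$, and $\iota$
changes the sign of $w$. There is one isolated fixed point, namely
$(\xi:z:w)=(0:0:1)$ on the exceptional cubic. The functions $\xi,\eta,z$ have orders
$2,1,1$ along its sphere, and orders $1,2,1$ along the image of the cubic. So these two
curves form the minimal resolution of $z^3=\xi\eta$, and the sphere is a root in an
orthogonal summand $A_2$ of $\Lambda$.

A definite lattice decomposes uniquely into indecomposable orthogonal summands (Eichler).
A unimodular sublattice splits off orthogonally, so it is a sum of unimodular
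indecomposable summands. It is therefore orthogonal to our summand $A_2$, and the fixed
point is anchored.
\end{proof}

\section{The deformation types}

\begin{teo}\label{nondef}
A deformation class contains $S_J$ for at most $C'(K^2)^3\,(3r)!$ subsets $J$, where $C'$
is an absolute constant.
\end{teo}

\begin{proof}
Consider the moduli space of canonical surfaces with $q=0$ and with the same $p_g$ and
$K^2$ as the $S_J$. A \emph{$J$-structure} on such a surface $X$ is a morphism
$\pi:X\to Y$ of degree two, onto the fibre of $\sY$ over some point of $U$, such that
\begin{enumerate}
\item $X$ is birational over $Y$ to $\{w^2=b\}$ for some $b\in H^0(2L)$;
\item $\Anc(\pi)=\tilde J$.
\end{enumerate}
The section $b$ is then admissible, by Lemma \ref{anchor}(iii). Let $\NN_J$ be the set of
surfaces which have a $J$-structure. It contains $X_J$, by Lemma \ref{anchor}(iv).

The set $\NN_J$ is constructible. To see this, stratify the variety of pairs $(Y,b)$ so that
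on each stratum the canonical models form a family, and so that the map to $Y$ is either a
morphism of families or a morphism on no fibre. By Lemma \ref{anchor}(ii), condition (2)
holds on a union of connected strata.

We claim that $\NN_J$ is open and closed. It suffices to test this on families
$\sX\to\DD$ of canonical surfaces over germs of algebraic curves. We may shrink $\DD$ and
make finite base changes.

\medskip\noindent{\bf Step I: if $X_0\in\NN_J$, then $X_t\in\NN_J$.}
By Proposition \ref{stable}, $\pi$ extends to $\sX\to\sY_\DD:=\sY\times_U\DD$. Condition
(2) is preserved, by Lemma \ref{anchor}(ii).

Remove from $\sY_\DD$ the singular locus and the locus over which $\pi$ is not finite. The
removed set is finite over $\DD$. Over its complement $\pi$ is a flat double cover, defined
by a line bundle $\sL$ and a section of $\sL^2$. On $Y_0$ we have $\sL\cong L(-R')$, where
$2R'$ is the even part of the divisor of $b$. By Lemma \ref{adjoint}(i), $R'$ consists of
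curves over $E+T_1'$, so it extends to a Weil divisor on $\sY_\DD$.

The reflexive extension of $\sL\otimes L^{-1}(R')$ is trivial on $Y_0$ minus a finite set.
Locally $\sY_\DD$ is the product of a quotient singularity and a disc, so its local class
group injects into that of $Y_0$. Hence this sheaf is invertible. It is trivial on $Y_0$,
and so on every $Y_t$, because $H^1(\hol_{Y_t})=0$. Thus $X_t$ is defined by a section of
$2L-2R'$, which gives (1).

\medskip\noindent{\bf Step II: if $X_t\in\NN_J$ for $t\ne0$, then $X_0\in\NN_J$.}
We may assume that the $J$-structures $(Y_t,b_t)$ vary algebraically with $t\ne0$. The
fibres in $\Phi_1$ and $\Phi_2$ have limits, which a priori need not be ordinary or
distinct. Equations \eqref{eqY} still define an algebra structure on
$\bigoplus L_\theta^{-1}$, hence a flat limit $Y_0$. It is reduced and irreducible, because
of the branching along the $T_i'$. The space
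$H^0(Y_t,2L)=\bigoplus H^0(P,2M-L_\theta)$ does not depend on $t$. After rescaling, $b_t$ has
a limit $b_0\neq0$.

We obtain a family $\sX'$, birational to $\sX$, with reduced central fibre
$X_0'=\{w^2=b_0\}$. Each component of $X'_0$ dominates $Q$, so it is not ruled. On the other
hand $\sX$ has a simultaneous resolution (\cite{Tj}), and exceptional divisors over a smooth
variety are ruled (cf.\ \cite{MM}). Hence $X_0'$ is irreducible, and
$\sX'\dashrightarrow\sX$ is an isomorphism at the generic points of the central fibres.

The covering involution acts biregularly on $\sX$, and the dimensions of its eigenspaces in
$H^0(K_{X_t})$ are constant. So a resolution of $Y_0$ has geometric genus
$p_g(Y_t)=\sum_\theta h^0(K_P+L_\theta)$. This means that every section of every
$K_P+L_\theta$ gives a holomorphic form on that resolution. Such a section must vanish on
$$\lfloor\theta_0E+\theta_1D_1+\theta_2D_2\rfloor,$$
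where $\theta_0$ is the fractional part of $2\theta_1+2\theta_2$.

Suppose that the limit of $\Phi_1$ is not reduced, or that it passes through a quadruple
point. Then this divisor is nonzero for $\theta=(\frac23,0)$. That is impossible, because
$K_P+L_\theta=\frac23(NF_1+NF_2+kF_0)$ has no base points. The same argument applies to
$\Phi_2$.

Suppose next that $\Phi_1$ and $\Phi_2$ acquire a common ordinary fibre $F$. Then all
sections for $\theta=(\frac23,\frac13)$ vanish on $F$. There is a nonzero section by
Riemann--Roch, since $L_\theta(L_\theta+E)\ge\frac{52}9N^2-4N^2>0$. Replacing $F$ in its
divisor by another fibre, we reach a contradiction. Therefore $Y_0$ is a member of $\sY$.

Every anti-invariant $2$-form on $X_0$ extends to $\sX$. So every element of $H^-$ for $b_0$
is a limit of elements of $H^-$ for $b_t$, and it vanishes on $\tilde J$. Thus $b_0$ is
admissible. By Lemma \ref{adjoint} we have a morphism $\pi_0:X_0\to Y_0$, and by Proposition
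\ref{stable} it extends to a morphism $\pi':\sX\to\sY'_\DD$ for some arc in $U$.

The involutions of $\sX$ defined by $\pi'$ and by the given rational map
$\pi:\sX\dashrightarrow\sY_\DD$ agree on $X_0$. They are equal, since $X_0$ has no vector
fields. So $\sY_\DD$ and $\sY'_\DD$ are both the relative canonical model of $\sX/\iota$, and
$\pi$ is a morphism. Lemma \ref{anchor}(ii) now gives $\Anc(\pi_0)=\tilde J$.

\medskip\noindent{\bf Step III: counting.}
If $X$ is deformation equivalent to $X_J$, then $X$ has a $J$-structure. We bound the number
of sets $J$ for which this can happen. We use Xiao's theorem \cite{X} that a canonical surface
has at most $42^2K^2$ automorphisms. Note also that $K_Y^2\le K^2$, by \eqref{large}.

The involution $\iota\in\Aut(X)$ determines $Y$ as the canonical model of $X/\iota$, together
with the subset $\Anc(\pi)$. The pair $\gamma_1,\gamma_2\in\Aut(Y)$ determines $Y/G$ and the
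negative curves in the branch locus. It therefore determines $p:Y\to P$ up to an automorphism
of $P$ preserving $E+\sum T_i'$. Such an automorphism descends to $Q$ and fixes the ample class
$H$, so it lies in a fixed finite group. Finally, $p$ and an ordering of the $3r$ fibres in
$\Phi_1$ determine $J$. This gives the bound.
\end{proof}

\section{Moving the singular points}

\begin{teo}\label{diff}
For fixed numerical parameters, the surfaces $S_J$ are orientedly diffeomorphic.
\end{teo}

\begin{proof}
We let the product $f_1(x)g_1(y)$ in \eqref{eqY} vary among all polynomials
$$d(x,y)=f_1(x)y^k+\sum_{j<k}d_j(x)y^j,\qquad\deg d_j\le N .$$
Let $\sW$ be the set of data $\mathbf w=(d,e,P_1,\tau_1,\dots,P_m,\tau_m)$ of the following
kind. The polynomial $e$ is as in \eqref{eqe}. The $P_j$ are distinct points of $\C^2$ at which
polynomials of bidegree $(3r-1,3r-1)$ interpolate arbitrary $2$-jets, and $\tau_j$ is a tangent
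direction at $P_j$. We require that
\begin{itemize}
\item $d$ is singular at $P_j$, and its quadratic part vanishes on $\tau_j$;
\item $e$ vanishes at $P_j$, and its differential vanishes on $\tau_j$.
\end{itemize}
These are independent affine linear conditions on $(d,e)$. So $\sW$ is an affine bundle over a
Zariski open subset of $(\C^2\times\PP^1)^m$, hence a connected complex manifold. It contains the
submanifold $\sW_J$ of data used in section 2. There $d=f_1g_1$, the points $P_j$ are those given
by $J$, and $\tau_j=\partial/\partial x$.

A number $\lambda\in(0,1]$ acts on $\sW$ through $(x,y)\mapsto(x,\lambda y)$. It sends $d$ to
$\lambda^kd(x,y/\lambda)$ and $e$ to $\lambda^le(x,y/\lambda)$. Let $\sW^\delta$ be the open set
where the coefficients of all $d_j,e_j$ and the $y$-coordinates of all $P_j$ have modulus less than
$\delta$. This set is stable under the action, and every path in $\sW$ is moved into it by a small
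$\lambda$. Hence $\sW^\delta$ is connected.

The curve $\{d=0\}$ does not in general pass through the quadruple points, so we correct it in a
non-holomorphic way. Write $d=f_1(x)g(y)+h(x,y)$ with $\deg_xh<N$. Fix a smooth function $\beta(y)$
which equals $1$ near $|y|\le1$ and $0$ near $|y|\ge2$. Let $X'_{\mathbf w}$ be the cover of $P$
defined as in section 2, with $B''=\{e=0\}$ and with
$$f_1g+\beta h\quad\text{in place of}\quad f_1g_1 .$$
For $\mathbf w\in\sW_J$ we have $h=0$, and we recover the algebraic surface $X_J'$.

Take $\delta$ small and $\mathbf w\in\sW^\delta$. Over the \emph{neck} $1\le|y|\le2$ the branch
curves are smooth and disjoint, so there $X'_{\mathbf w}$ is a smooth manifold. Elsewhere it is a
complex surface. Over $|y|\ge2$ it varies equisingularly.

Call $\mathbf w$ \emph{good} if the following three conditions hold.
\begin{itemize}
\item At each $P_j$ the curve $\{d=0\}$ has a node, and $\{e=0\}$ is smooth and simply tangent to
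one branch.
\item Each $P_j$ has two preimages in $Q$, and these lie on no other branch curve.
\item All other singular points of $X'_{\mathbf w}$ over $|y|\le1$ are rational double points.
\end{itemize}
The first two conditions say that over the $P_j$ we have $6m$ singular points as in the first row
of the table. Near these points the family is equisingular. Being at most a rational double point
is a Zariski open condition, and there are no singular points near $|y|=1$. So the data which are
not good form a closed analytic subset of $\sW^\delta$. Its complement is connected, and it
contains the data defining the surfaces $S_J$.

Along a path of good data, resolve the nonrational singular points simultaneously. We obtain a
family of compact spaces $X_{\mathbf w}$ which is a submersion away from rational double points,
and which near these points is a family of complex hypersurfaces. By the theorems of Ehresmann and
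Tjurina \cite{Tj}, the minimal resolutions of the $X_{\mathbf w}$ are orientedly diffeomorphic.
\end{proof}

The same argument shows that the good part of $\sW_J\cap\sW^\delta$ is connected. Hence the
deformation type of $S_J$ does not depend on the choice of $g_1$ and $e$.

\section{Symplectomorphism and final comments}

We recall the construction of \cite{C2}. Let $X$ be a compact space which is a symplectic manifold
outside finitely many points. Assume that near each of these it is a rational double point
$\{f=0\}\subset\C^3$, with the restriction of a K\"ahler form. Replace $\{f=0\}$ by
$\{f=c\beta\}$, where $\beta$ is a bump function and $c\ne0$ is small. The new hypersurface is
complex where $\beta$ is constant, and $C^1$-close to a complex one elsewhere. So we obtain a
symplectic manifold.

In a smooth family of such spaces, one value of $c$ works for all nearby parameters. By Moser's
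theorem, the smoothings are therefore symplectomorphic if the cohomology class is constant. For a
canonical surface with a K\"ahler form in the class $K$, the result is the canonical symplectic
structure of the minimal model. It does not depend on the K\"ahler form, and it is a deformation
invariant.

\begin{teo}\label{sympl}
For fixed numerical parameters, the surfaces $S_J$ are canonically symplectomorphic.
\end{teo}

\begin{proof}
Fix a path in $\sW$ from $\sW_J$ to $\sW_{J'}$. Scale it by a small $\lambda$. Then perturb it, by
an arbitrarily small amount, to a smooth path of good data with ends in $\sW_J$ and $\sW_{J'}$. We
must construct along this path forms on $X_{\mathbf w}$ which are K\"ahler outside the neck and
symplectic on the neck, and which lie in the class
$$\alpha_0-Z-Z',\qquad\alpha_0=K_0+\tfrac23\kappa F_0+M .$$
Here $Z$ is the sum of the $6m$ exceptional cubics, and $Z'$ is the sum of the $m_1$ elliptic curves
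and of twice the $m_2$ curves of genus $2$. This class is constant along the path, and at the two
ends it is the canonical class.

Let $\sI$ be the ideal sheaf on $\PP^1\times\PP^1$ of the subschemes $(P_j,\tau_j)$ of length two.
By the interpolation property, $\sI(3r,3r)$ is $0$-regular, hence globally generated. Its inverse
image on $X_{\mathbf w}$ is locally $(w^2,\xi^2)=\hol(-2Z)$. Half the Fubini--Study form of this
linear system is thus a semipositive form $\sigma$ in the class $\frac{3r}2(F_0+F_1)-Z$. We define
it using the Hermitian product on polynomials obtained by transporting a fixed one by the scaling
$\lambda$. Before scaling, the form is smooth near $y=\infty$. So on the neck $\sigma$ is bounded
independently of $\lambda$.

Similarly, take the ideal sheaf on $Q$ which equals $(\eta,\xi^2)$ at the first $m_1$ special points
of $B'$, and $(\xi,\eta)^4$ at the other $m_2$. It is generated by sections of $4(m_1+m_2)H_0$, and
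its inverse image is $\hol(-6Z')$. This gives a semipositive form $\sigma'$ in the class
$\frac23(m_1+m_2)H_0-Z'$.

Put $\alpha_1=\frac{3r}2(F_0+F_1)+\frac23(m_1+m_2)H_0$, and let $\sigma_0$ be a semipositive form on
$Q$ in this class. By \eqref{large}, $\alpha_0-\alpha_1$ is ample on $P$. The tautological sections
embed all the $X'_{\mathbf w}$ in a fixed compact part of the total space of
$\bigoplus_{\theta\ne0}L_\theta\oplus\hol(M)$. Fix a K\"ahler form $\Omega$ on this total space in
the class $\alpha_0-\alpha_1$.

The divisor $-Z-Z'$ is relatively ample for $X_{\mathbf w}\to X'_{\mathbf w}$. So it has a curvature
form $\vartheta$, supported near $Z+Z'$, such that $\Omega+\tau\vartheta$ is K\"ahler outside the
neck for small $\tau>0$. We can choose $\vartheta$ smoothly along the path, and $\tau$ constant. The
form
$$\Omega+(1-\tau)(\sigma+\sigma')+\tau(\sigma_0+\vartheta)$$
has the required class, and it is K\"ahler outside the neck.

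On the neck it is the restriction of an ambient K\"ahler form which lies between $\Omega$ and a
multiple of $\Omega$ independent of $\lambda$. As $\lambda\to0$, the neck of $X_{\mathbf w}$ converges
in $C^1$ to the complex submanifold given by $d=f_1y^k$ and $e=\varphi y^l$. Hence the form is
symplectic on the neck for small $\lambda$.
\end{proof}

This completes the proof of the Main Theorem.

The theorem does not cover the whole region $2\chi-6\le K^2\le9\chi$. Its upper slope $9$ is the best
possible, by the Bogomolov--Miyaoka--Yau inequality. Its lower slope $4$ is the limit of the slopes of
our double covers, and we do not know whether it can be lowered. On the Noether line itself there are
at most two deformation types (\cite{Ho1}). Our surfaces contain curves of square $-3$, so they say
nothing about spin manifolds. Finally, we do not know whether exponential growth is the true order for
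simply connected surfaces; compare the upper bound $(K^2)^{77(K^2)^2}$ of \cite{C1}.

\begin{thebibliography}{AAK}

\bibitem[AAK]{AAK} A. Akhmedov, D. Auroux, L. Katzarkov, \emph{Canonical symplectic forms on Horikawa
surfaces}, arXiv:2612.00600.

\bibitem[AK]{AK} A. Akhmedov, L. Katzarkov, \emph{Diffeomorphisms between Horikawa surfaces on the
Noether line}, arXiv:2612.00580.

\bibitem[BHH]{BHH} G. Barthel, F. Hirzebruch, T. H\"ofer, \emph{Geradenkonfigurationen und Algebraische
Fl\"achen}, Vieweg, 1987.

\bibitem[CV]{CV} E. Calabi, E. Vesentini, \emph{On compact, locally symmetric K\"ahler manifolds},
Ann. of Math. 71 (1960).

\bibitem[C1]{C1} F. Catanese, \emph{Chow varieties, Hilbert schemes and moduli spaces of surfaces of
general type}, J. Algebraic Geom. 1 (1992).

\bibitem[C2]{C2} F. Catanese, \emph{Canonical symplectic structures and deformations of algebraic
surfaces}, Commun. Contemp. Math. 11 (2009).

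\bibitem[CW]{CW} F. Catanese, B. Wajnryb, \emph{Diffeomorphism of simply connected algebraic surfaces},
J. Differential Geom. 76 (2007).

\bibitem[Ch]{Ch} Z. Chen, \emph{On the geography of surfaces. Simply connected minimal surfaces with
positive index}, Math. Ann. 277 (1987).

\bibitem[GR]{GR} H. Grauert, O. Riemenschneider, \emph{Verschwindungss\"atze f\"ur analytische
Kohomologiegruppen auf komplexen R\"aumen}, Invent. Math. 11 (1970).

\bibitem[Hi]{Hi} F. Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. 266
(1984).

\bibitem[Ho1]{Ho1} E. Horikawa, \emph{Algebraic surfaces of general type with small $c_1^2$, I},
Ann. of Math. 104 (1976).

\bibitem[Ho2]{Ho2} E. Horikawa, \emph{On deformations of holomorphic maps III}, Math. Ann. 222 (1976).

\bibitem[M1]{M1} M. Manetti, \emph{Iterated double covers and connected components of moduli spaces},
Topology 36 (1997).

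\bibitem[M2]{M2} M. Manetti, \emph{On the moduli space of diffeomorphic algebraic surfaces}, Invent.
Math. 143 (2001).

\bibitem[MM]{MM} T. Matsusaka, D. Mumford, \emph{Two fundamental theorems on deformations of polarized
varieties}, Amer. J. Math. 86 (1964).

\bibitem[No]{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup.
16 (1983).

\bibitem[Pa]{Pa} R. Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine Angew. Math. 417
(1991).

\bibitem[Pe]{Pe} U. Persson, \emph{Chern invariants of surfaces of general type}, Compositio Math. 43
(1981).

\bibitem[RU]{RU} X. Roulleau, G. Urz\'ua, \emph{Chern slopes of simply connected complex surfaces of
general type are dense in $[2,3]$}, Ann. of Math. 182 (2015).

\bibitem[Tj]{Tj} G. N. Tjurina, \emph{Resolution of singularities of flat deformations of double
rational points}, Funct. Anal. Appl. 4 (1970).

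\bibitem[X]{X} G. Xiao, \emph{Bound of automorphisms of surfaces of general type, I}, Ann. of Math. 139
(1994); \emph{II}, J. Algebraic Geom. 4 (1995).

\bibitem[Y]{Y} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc.
Nat. Acad. Sci. USA 74 (1977).

\end{thebibliography}

\end{document}
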